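\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\BB}{\mathbb B}
\newcommand{\mm}{\mathfrak m}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\GH}{\mathrm{GH}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Sharp quantitative Colding's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
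We prove that the Gromov--Hausdorff distance between the round sphere and a closed $n$-manifold with $\Ric\ge n-1$ is bounded above and below by dimensional multiples of the volume deficit. The same holds for the deficits of the radius and of the $n$-th eigenvalue. Thus the optimal exponent in the stability theorems of Colding, Petersen and Aubry is $1$ in every dimension. For the local problem, where balls have uniformly almost Euclidean volume, the optimal exponent is $1/2$ when $n\ge4$. Both results come from a sharp estimate on the length of the one-dimensional fibres of a harmonic chart.
\end{abstract}

\tableofcontents

\section{Introduction}

Under a positive lower bound on the Ricci curvature, the round sphere is extremal for volume, radius and spectral gap. Almost extremal manifolds are known to resemble the sphere. This paper determines how close the resemblance is.

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$ with $\Ric\ge(n-1)g$. Let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $-\Delta$, and let $\rad(M)=\min_p\max_x d(p,x)$. The theorems of Bishop, Myers and Lichnerowicz show that the five \emph{deficits}
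\begin{equation}\label{deficits}
\begin{gathered}
\delta_{\vol}=1-\frac{\vol(M)}{\vol(\Sn)},\qquad
\delta_{\GH}=d_{\GH}(M,\Sn),\qquad
\delta_{\rad}=\pi-\rad(M),\\
\delta_n=1-\frac n{\lambda_n},\qquad \delta_{n+1}=1-\frac n{\lambda_{n+1}}
\end{gathered}
\end{equation}
lie in $[0,\pi]$. The qualitative picture is due to Colding \cite{Co1,Co2}, Cheeger--Colding \cite{CC97}, Petersen \cite{Pe} and Aubry \cite{Au}.

\begin{theorem}\label{thm:classical}
For every $\tau>0$ there is $\delta=\delta(n,\tau)>0$ such that, if one of the deficits \eqref{deficits} is at most $\delta$, then all of them are at most $\tau$ and $M$ is diffeomorphic to $\Sn$.
\end{theorem}

Our main result gives the optimal relation between $\delta$ and $\tau$.

\begin{theorem}[Sharp quantitative Colding's Theorem]\label{thm:main}
For every $n\ge2$ there is $C(n)$ with the following property. If $M^n$ is closed and connected with $\Ric\ge(n-1)g$, then each of the deficits \eqref{deficits} is at most $C(n)$ times any other. In particular
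\begin{equation}\label{eq:main}
\frac1{C(n)}\Big(1-\frac{\vol(M)}{\vol(\Sn)}\Big)\le d_{\GH}(M,\Sn)\le C(n)\Big(1-\frac{\vol(M)}{\vol(\Sn)}\Big).
\end{equation}
If moreover $\delta_{\vol}\le1/C(n)$, there is a $(1+C(n)\delta_{\vol})$-Lipschitz diffeomorphism $\Phi:M\to\Sn$ with
\[
|d_{\Sn}(\Phi(x),\Phi(x'))-d(x,x')|\le C(n)\delta_{\vol}\qquad\text{for all }x,x'\in M.
\]
\end{theorem}

Colding also proved a local stability theorem \cite{Co3}. There the optimal exponent is different. We write $\BB_r$ for the Euclidean ball of radius $r$ centred at $0$, and $\omega_n=|\BB_1|$.

\begin{theorem}[Local version]\label{thm:local}
Let $M^n$ be complete with $\Ric\ge-\delta g$, let $R=1000$, and assume that $\vol(B_R(x))\ge(1-\delta)\omega_nR^n$ for every $x\in B_1(p)$. Then
\[
d_{\GH}(B_1(p),\BB_1)\le C(n)\sqrt\delta .
\]
For $n\ge4$ the rate $\sqrt\delta$ cannot be improved, even among Ricci-flat manifolds.
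\end{theorem}

Both theorems rest on an estimate for the splitting maps of Cheeger and Colding. For a map $u$ with values in $\R^n$, let $A=(\langle\nabla u_i,\nabla u_j\rangle)_{ij}$ be its Gram matrix.

\begin{theorem}[Distortion of harmonic charts]\label{thm:chart}
For every $n\ge2$ there are $\eps_0,C>0$ with the following property. Let $M^n$ be complete with $\Ric\ge-\eps_0g$, and let $0<\eps\le\eps_0$. Assume that $\Ric\ge-\eps g$ on $B_{100}(p)$, and that $u:B_{100}(p)\to\R^n$ is harmonic with
\[
u(p)=0,\qquad \fint_{B_{100}(p)}|A-I|\le\eps .
\]
Then $u$ is a diffeomorphism of $B_1(p)$ onto a set containing $\BB_{1-C\eps}$, and
\begin{equation}\label{eq:chart}
\big||u(x)-u(x')|-d(x,x')\big|\le C\eps\qquad\text{for all }x,x'\in B_1(p).
\end{equation}
\end{theorem}

We now place these statements among the known ones.
\begin{itemize}
\item To our knowledge, the best earlier rates in Theorem \ref{thm:classical} are those of Aubry \cite{Au}. They bound $\delta_{\GH}$ by a power of the other deficits, with an exponent that tends to $0$ as $n\to\infty$. The extension of Colding's theorem to singular spaces in \cite{HM} is qualitative. Since \eqref{eq:main} is two-sided, it leaves only the constant to be improved.
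\item The usual Bishop--Gromov argument gives $\delta_{\rad}\le C\delta_{\vol}^{1/n}$. Theorem \ref{thm:main} gives $\delta_{\rad}\le C\delta_{\vol}$.
\item Cavalletti, Mondino and Semola \cite{CMS} proved $\pi-\operatorname{diam}\le C(\lambda_1-n)^{1/n}$ on essentially non-branching $\mathrm{CD}(n-1,n)$ spaces, where this exponent is optimal. They also estimated the shape of almost optimal functions. Related stability results \cite{CMM,MO,FV} concern almost optimal sets and functions. None of these estimates the distance of the space from the sphere.
\item The diffeomorphism property in Theorem \ref{thm:chart} is due to Cheeger, Jiang and Naber \cite{CJN}, and \eqref{eq:chart} with an error $o(1)$ is due to Cheeger and Colding \cite{CC96}. The classical proof passes from integral to pointwise bounds through the segment inequality, and loses a power depending on $n$. The new point is that no loss is necessary.
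\end{itemize}

\begin{remark}
Our constants are not explicit, because we use the qualitative theory to get started. In Theorem \ref{thm:local} the volume condition is imposed at every centre in $B_1(p)$, whereas \cite{Co3} needs it only at $p$. We do not determine the optimal local exponent for $n\le3$.
\end{remark}

\subsection*{An overview of the proof}

Our argument bears some resemblance to that of \cite{CMS}. There the space is decomposed into one-dimensional pieces, and the deficit is shown to be small on most of them. The pieces are then compared by a transversal estimate, at a scale equal to a power of the deficit.

We use two decompositions. The first consists of the transport rays of a distance function $d_p$. It shows that $\cos d_p$ is almost optimal for the spectral gap, with a linear error (Section \ref{s:1d}). The resulting eigenfunctions give a harmonic chart on the cone over $M$.

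The second decomposition consists of the parallel straight lines of a harmonic chart, normalized so that $h=I-A\ge0$. To first order, the excess length of a line with direction $e$ is $\frac12\int h(e,e)$, so a typical line has excess $O(\eps)$. To bound the distance between two \emph{given} points, we need such a line inside a prescribed tube of radius $\eps^2$. The averages of $h$ on balls of this size can be of order $\eps\log(1/\eps)$, as near the tip of a two-dimensional cone. We show that the longitudinal component $h(e,e)$, averaged on the tube, has no such logarithm.

This transversal estimate comes from two relations which hold up to quadratic errors:
\[
-\Delta h\ge0,\qquad \dv\big(h-\tfrac12(\tr h)I\big)=0 .
\]
The first is Bochner's formula, and the second expresses that the coordinates are harmonic. We test them with a regularization of the vector field that appears in monotonicity formulas of Price type \cite{Pr}. The quadratic errors are of order $\eps^{1+1/(2n)}$ at each scale, so they can be summed over $\log(1/\eps)$ scales. Summability over scales of the errors of a splitting function is also the theme of the nondegeneration theorem of \cite{CJN}, which we do not use.

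\section{Background material}

The letters $c,C$ denote positive constants depending only on $n$, and so do the constants in $O(\cdot)$. For matrices we write $P:Q=\sum P_{ij}Q_{ij}$, and $|P|$ is the corresponding norm. Inequalities between symmetric matrices are meant as quadratic forms.

\subsection{Elliptic estimates}

Let $M^n$ be complete with $\Ric\ge-(n-1)g$. On balls of radius $s\le1000$, the doubling, Poincar\'e and Sobolev inequalities hold with dimensional constants. Moser iteration gives the following two estimates for a function $v\ge0$ and constants $\Lambda,b\ge0$, see \cite{SC}:
\begin{align}
\Delta v\ge-\Lambda v\ \text{ on }B_{2s}(x)&\ \Longrightarrow\ \sup_{B_s(x)}v\le C(n,\Lambda)\fint_{B_{2s}(x)}v,\label{MV}\\
\Delta v\le b\ \text{ on }B_{4s}(x)&\ \Longrightarrow\ \fint_{B_s(x)}v^{1+1/n}\le C\Big(\inf_{B_s(x)}v+b\Big)^{1+1/n}.\label{WH}
\end{align}
For $1\le s\le1000$ there is a smooth cut-off function $0\le\varphi\le1$, equal to $1$ on $B_s(x)$ and supported in $B_{2s}(x)$, with $|\nabla\varphi|+|\Delta\varphi|\le C$ \cite{CC96}.

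\subsection{Qualitative stability}

Besides Theorem \ref{thm:classical}, we use the following results.

\begin{theorem}[\cite{Co3,CC97}]\label{thm:volconv}
If complete $n$-manifolds with a uniform lower Ricci bound converge in the pointed Gromov--Hausdorff sense to a smooth $n$-manifold, then their volume measures converge. If $\Ric\ge-\delta g$ and $\vol(B_R(p))\ge(1-\delta)\omega_nR^n$, then $B_{R/2}(p)$ converges to $\BB_{R/2}$ in the measured Gromov--Hausdorff sense as $\delta\to0$.
\end{theorem}

\begin{theorem}[\cite{CC96}, {\cite[Lemma 1.21]{CN}}, {\cite[Theorem 7.10]{CJN}}]\label{thm:reif}
For every $\eta\in(0,1/2)$ there is $\tau=\tau(n,\eta)>0$ with the following property. Let $M^n$ be complete with $\Ric\ge-\tau g$, and let $u:B_{50}(p)\to\R^n$ be harmonic with $A\le(1+\tau)I$ and $\fint_{B_{50}(p)}(|A-I|+|\nabla^2u|^2)\le\tau$. Then $u$ is a diffeomorphism of $B_5(p)$ onto its image, and for $x,x'\in B_5(p)$
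\begin{equation}\label{eq:holder}
\big||u(x)-u(x')|-d(x,x')\big|\le\eta,\qquad d(x,x')\le C|u(x)-u(x')|^{1-\eta}.
\end{equation}
\end{theorem}

From now on we fix $\eta=1/(8n^2)$.

\begin{lemma}\label{lem:start}
Under the assumptions of Theorem \ref{thm:chart}, with $\eps_0$ small, we have $A\le(1+C\eps)I$ on $B_{50}(p)$, and the conclusions of Theorem \ref{thm:reif} hold. Moreover $u(B_5(p))\supset\BB_4$, and $cs^n\le\vol(B_s(x))\le Cs^n$ for $x\in B_5(p)$ and $s\le10$.
\end{lemma}

\begin{proof}
For a unit vector $\xi\in\R^n$, Bochner's formula gives
\begin{equation}\label{eq:bochner}
\tfrac12\Delta A(\xi,\xi)\ge|\nabla^2(\xi\cdot u)|^2-\eps A(\xi,\xi).
\end{equation}
Hence $v=(A(\xi,\xi)-1)_++\eps$ satisfies $\Delta v\ge-2v$, and \eqref{MV} gives $v\le C\eps$ on $B_{50}(p)$. Next integrate \eqref{eq:bochner} against a cut-off function, writing its left-hand side as $\frac12\Delta(A(\xi,\xi)-1)$. This gives $\fint_{B_{50}(p)}|\nabla^2u|^2\le C\eps$, so Theorem \ref{thm:reif} applies.

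The set $u(B_5(p))\cap\BB_4$ is open, contains $0$, and is closed in $\BB_4$ by \eqref{eq:holder}. It therefore equals $\BB_4$. Since $u$ is $2$-Lipschitz, $\vol(B_5(p))\ge c$. The volume bounds follow from the Bishop--Gromov inequality.
\end{proof}

\section{One dimensional estimates}\label{s:1d}

In this section $M^n$ is closed and connected with $\Ric\ge(n-1)g$, and averages are taken over $M$. We bound the spectral deficit by the volume and radius deficits. The test functions are those of \cite{Co1,Pe}, and we only keep track of the errors. By Lichnerowicz's theorem, the quadratic form
\[
\mathcal Q(v)=\fint|\nabla v|^2-n\fint(v-\bar v)^2,\qquad \bar v=\fint v,
\]
is non-negative.

\begin{lemma}\label{lem:rays}
For every $p\in M$, the function $v=\cos d_p$ satisfies
\[
0\le\bar v\le\min\Big\{\delta_{\rad},\frac{\delta_{\vol}}{1-\delta_{\vol}}\Big\},\qquad \mathcal Q(v)\le2n\bar v .
\]
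\end{lemma}

\begin{proof}
Disintegrate the volume along the minimizing geodesics from $p$. On each of them the density $\vartheta(t)$, extended by zero after the cut point, is such that $\vartheta/\sin^{n-1}$ is non-increasing and at most $1$. For every smooth $\varphi\ge0$ on $[0,\pi]$, an integration by parts gives
\[
\int_0^\pi(\varphi'\sin t+n\varphi\cos t)\,\vartheta\,dt=\int_0^\pi(\varphi\sin^nt)'\,\frac{\vartheta}{\sin^{n-1}t}\,dt\ge0 .
\]
We now integrate over the rays. The choice $\varphi=1$ gives $\bar v\ge0$. The choice $\varphi=1+\cos t$ gives $\fint|\nabla v|^2\le n\fint v^2+n\bar v$, so $\mathcal Q(v)\le n\bar v+n\bar v^2\le2n\bar v$.

Since $\vartheta\le\sin^{n-1}$, we have $\int_M(1+v)\le\vol(\Sn)$. This is the bound in terms of $\delta_{\vol}$. Finally choose $p'$ with $d(p,p')\ge\pi-\delta_{\rad}$. The triangle inequality gives $\cos d_p+\cos d_{p'}\le\delta_{\rad}$. As $\cos d_{p'}$ has non-negative mean, $\bar v\le\delta_{\rad}$.
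\end{proof}

\begin{proposition}\label{prop:spec}
We have $\delta_{n+1}\le C\min\{\delta_{\vol},\delta_{\rad}\}$.
\end{proposition}

\begin{proof}
We may assume that $\delta=\min\{\delta_{\vol},\delta_{\rad}\}$ is small. By Theorems \ref{thm:classical} and \ref{thm:volconv}, $M$ is then close to $\Sn$ in the measured Gromov--Hausdorff sense. Choose $p_0,\dots,p_n\in M$ corresponding to an orthonormal basis of $\R^{n+1}$. The covariance matrix of the functions $\cos d_{p_i}$ is close to $I/(n+1)$. So $v=\sum\xi_i\cos d_{p_i}$ satisfies $\fint(v-\bar v)^2\ge c|\xi|^2$.

On the other hand, Lemma \ref{lem:rays} and the triangle inequality for $\sqrt{\mathcal Q}$ give $\mathcal Q(v)\le C\delta|\xi|^2$. The min-max principle yields $\lambda_{n+1}\le n+C\delta$.
\end{proof}

\section{The distortion of harmonic charts}\label{s:chart}

This section contains the proof of Theorem \ref{thm:chart}. The main task is to prove \eqref{eq:chart}. For this we may assume $n\ge4$: otherwise replace $M$ by $M\times\R^2$ and $u$ by $(u,\mathrm{id})$, which changes $\eps$ by a dimensional factor. By Lemma \ref{lem:start}, after dividing $u$ by $1+C\eps$ we may also assume $A\le I$ on $B_{50}(p)$. In particular $u$ is $1$-Lipschitz on $B_{10}(p)$. Set $h=I-A$. By \eqref{eq:bochner},
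\begin{equation}\label{eq:h}
0\le h\le I,\qquad \Delta h\le2\eps I\quad\text{on }B_{50}(p),\qquad \int_{B_5(p)}\tr h\le C\eps .
\end{equation}
Here $\Delta$ acts on each entry.

We identify $B_5(p)\cap u^{-1}(\BB_3)$ with $\BB_3$ through $u$. In the coordinates $z=u$, the inverse of the metric is $A$. The volume measure $\mm$ and the Laplacian are given by
\[
\sqrt{\det A}\;d\mm=dz,\qquad \Delta=A_{kl}\partial_k\partial_l ,
\]
the second formula because the coordinates are harmonic. The symbols $D$, $\dv$ and $\Delta_0$ denote Euclidean operators. By \eqref{eq:holder},
\begin{equation}\label{eq:mass}
\mm(\BB_s(a))\le Cs^{n(1-\eta)}\qquad\text{for }a\in\BB_2,\ s\le1 .
\end{equation}
We shall also use that, uniformly for symmetric matrices $0\le P\le I$,
\begin{equation}\label{eq:det}
\sqrt{\det(I-P)}=1-\tfrac12\tr P+O(|P|^2).
\end{equation}

\subsection{The linearized inequality}

For a vector field $X$ on $\R^n$, put
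\[
\EE(X)=\tfrac12(\dv X)I-\tfrac12(DX+DX^T).
\]

\begin{lemma}\label{lem:key}
Let $X$ be a vector field and $Y$ a field of symmetric matrices, both smooth and compactly supported in $\BB_3$. If $\EE(X)\ge Y$, then
\[
\int h:(-\Delta_0Y)\,d\mm\le C\eps\int(|DX|+|Y|)\,d\mm+C\int|h|^2\big(|D^3X|+|D^2Y|\big)\,d\mm .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Put $Z=\EE(X)-Y\ge0$. By \eqref{eq:h},
\[
\int h:\Delta Z\,d\mm=\int\Delta h:Z\,d\mm\le2\eps\int\tr Z\,d\mm .
\]
Since $\Delta Z=\Delta_0Z-h_{kl}\partial_k\partial_lZ$, we obtain
\begin{equation}\label{eq:k1}
\int h:\Delta_0Z\,d\mm\le C\eps\int|Z|\,d\mm+C\int|h|^2|D^2Z|\,d\mm .
\end{equation}

\textbf{Step 2.} Put $V=\Delta_0X$. Harmonicity gives $\int A:DV\,d\mm=\sum_j\int\langle\nabla u_j,\nabla V_j\rangle\,d\mm=0$. Also $\int(\dv V)\sqrt{\det A}\,d\mm=\int\dv V\,dz=0$. Therefore
\[
\int h:DV\,d\mm=\int\dv V\,d\mm=\int(\dv V)\big(1-\sqrt{\det A}\big)\,d\mm .
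\]
Using \eqref{eq:det} and $\EE(V)=\Delta_0\EE(X)$, we find
\begin{equation}\label{eq:k2}
\Big|\int h:\Delta_0\EE(X)\,d\mm\Big|\le C\int|h|^2|D^3X|\,d\mm .
\end{equation}
As $-\Delta_0Y=\Delta_0Z-\Delta_0\EE(X)$, the lemma follows from \eqref{eq:k1} and \eqref{eq:k2}.
\end{proof}

We now describe the vector fields to be used. Let $L\subset\R^n$ be a point or a line, and let $m\ge3$ be its codimension. Let $\Pi_L$ be the orthogonal projection onto the direction of $L$, so $\Pi_L=0$ for a point. Write $y=y(z)$ for the vector from the nearest point of $L$ to $z$, and set
\[
\ell_s=(s^2+|y|^2)^{1/2},\qquad 0<s\le1 .
\]
We have $D(\ell_s^{2-m}y)=\ell_s^{2-m}(I-\Pi_L)-(m-2)\ell_s^{-m}\,y\otimes y$. The trace of this matrix is $2\ell_s^{2-m}+(m-2)s^2\ell_s^{-m}$. Hence
\begin{equation}\label{eq:field}
\EE(\ell_s^{2-m}y)=\ell_s^{2-m}\,\Pi_L+\frac{m-2}2\,s^2\ell_s^{-m}I+(m-2)\ell_s^{-m}\,y\otimes y .
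\end{equation}
All three terms are non-negative. The second will be used when $L$ is a point, and the first when $L$ is a line. We also record that
\begin{equation}\label{eq:green}
-\Delta_0\ell_s^{2-m}=m(m-2)s^2\ell_s^{-m-2}.
\end{equation}

\subsection{Control on balls}

For $a\in\BB_2$ and $0<s\le1$, define
\[
\mathsf M(a,s)=s^{-n}\int_{\BB_s(a)}\tr h\,d\mm,\qquad
\mathsf N(a,s)=s^{-n}\int_{\BB_s(a)}|h|^2\,d\mm .
\]

\begin{lemma}\label{lem:higher}
We have $\mathsf N(a,s)\le Cs^{-n\eta}\big(\mathsf M(a,s)+\eps\big)^{1+1/n}$.
\end{lemma}

\begin{proof}
Let $x\in B_5(p)$ be the point with $u(x)=a$. By \eqref{eq:holder}, $d(p,x)\le3$, and
\[
B_s(x)\subset\BB_s(a)\subset B_t(x)\qquad\text{for some }t\text{ with }s\le t\le\min\{10,Cs^{1-\eta}\}.
\]
The function $v=\tr h$ satisfies $0\le v\le n$ and $\Delta v\le2n\eps$ on $B_{4t}(x)$. Moreover $|h|^2\le Cv^{1+1/n}$. So \eqref{WH} gives
\[
\mathsf N(a,s)\le C(t/s)^n\Big(\inf_{B_t(x)}v+\eps\Big)^{1+1/n}.
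\]
The infimum is at most $\fint_{B_s(x)}v\le C\mathsf M(a,s)$.
\end{proof}

\begin{proposition}\label{prop:balls}
For $a\in\BB_2$ and $\eps^2\le s\le1$,
\[
\mathsf M(a,s)\le C\eps\log(e/s),\qquad \mathsf N(a,s)\le C\eps^{1+1/(2n)} .
\]
\end{proposition}

\begin{proof}
Fix $a$. Suppose that $r\in[\eps^2,1]$ is such that
\begin{equation}\label{eq:boot}
\mathsf M(a,s)\le\eps^{1-1/(8n)}\qquad\text{for all }s\in[r,1].
\end{equation}

\textbf{Step 1.} We bound the quadratic errors. Since
\[
\Big(1-\frac1{8n}\Big)\Big(1+\frac1n\Big)-2n\eta\ge1+\frac1{2n},
\]
Lemma \ref{lem:higher} gives $\mathsf N(a,s)\le C\eps^{1+1/(2n)}$ for $s\in[r,1]$. Take $L=\{a\}$, so that $m=n$. Summing over dyadic annuli, we get for $s\in[r,1]$
\begin{equation}\label{eq:quad}
\int_{\BB_1(a)}|h|^2\ell_s^{-n}\,d\mm\le C\eps^{1+1/(2n)}\log(e/s)\le C\eps .
\end{equation}
Similarly, \eqref{eq:mass} gives $\int_{\BB_1(a)}\ell_s^{2-n}\,d\mm\le C$.

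\textbf{Step 2.} Choose smooth cut-off functions $\chi,\tilde\chi$ with values in $[0,1]$, as follows. The function $\chi$ equals $1$ on $\BB_{1/4}(a)$ and is supported in $\BB_{1/2}(a)$. The function $\tilde\chi$ equals $1$ on $\BB_{1/2}(a)$ and is supported in $\BB_1(a)$. Put
\[
X=\chi\,\ell_s^{2-n}y,\qquad Y=\Big(\frac{n-2}2\,\chi\,s^2\ell_s^{-n}-C_1\tilde\chi\Big)I .
\]
The derivatives of $\chi$ vanish where $|y|<1/4$. So \eqref{eq:field} gives $\EE(X)\ge Y$ for a suitable $C_1=C_1(n)$. Also
\[
|DX|+|Y|\le C\ell_s^{2-n},\qquad |D^3X|+|D^2Y|\le C\ell_s^{-n}.
\]
From $s\partial_s\ell_s^{2-n}=-(n-2)s^2\ell_s^{-n}$ and \eqref{eq:green} we obtain
\[
-\Delta_0Y=\Big(-\frac{n(n-2)}2\,\chi\;s\partial_s\big(s^2\ell_s^{-n-2}\big)+O(1)\Big)I .
\]
Set $K(s)=\int\chi\,s^2\ell_s^{-n-2}\tr h\,d\mm$. Lemma \ref{lem:key}, Step 1 and \eqref{eq:h} give
\[
-sK'(s)\le C\eps\qquad\text{for }s\in[r,1].
\]
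Since $K(1)\le C\eps$, it follows that $K(s)\le C\eps\log(e/s)$ on $[r,1]$. We have $\mathsf M(a,s)\le CK(s)$ for $s\le1/4$, and $\mathsf M(a,s)\le C\eps$ for $s\ge1/4$. Thus both claimed estimates hold on $[r,1]$.

\textbf{Step 3.} For $\eps_0$ small, $C\eps\log(e/\eps^2)<\eps^{1-1/(8n)}$. So whenever \eqref{eq:boot} holds, it holds with strict inequality. It holds for $r=1$ by \eqref{eq:h}, and $\mathsf M(a,\cdot)$ is continuous. Hence it holds for $r=\eps^2$.
\end{proof}

\subsection{Control on tubes}

The next estimate removes the logarithm for the longitudinal component.

\begin{proposition}\label{prop:tube}
Let $L$ be a line meeting $\BB_1$, with unit direction $e$. Let $r=\eps^2$ and $T=\{z\in\BB_{3/2}:|y|<r\}$. Then
\[
\int_T\big(h(e,e)+|h|^2\big)\,d\mm\le C\eps\,r^{n-1}.
\]
\end{proposition}

\begin{proof}
Here $m=n-1$, and we write $\ell=\ell_r$.

\textbf{Step 1.} For $r\le s\le1$, the set $T_s=\BB_2\cap\{|y|<s\}$ is covered by $C/s$ balls of radius $s$ centred in $\BB_2$. By Proposition \ref{prop:balls} and \eqref{eq:mass},
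\[
\int_{T_s}|h|\,d\mm\le C\eps s^m\log(e/s),\qquad
\int_{T_s}|h|^2\,d\mm\le C\eps^{1+1/(2n)}s^m,\qquad
\mm(T_s)\le Cs^{m-n\eta}.
\]
The second bound, with $s=r$, takes care of the term $|h|^2$ in the statement. The same bounds with $s=1$ hold on all of $\BB_2$. Summing over dyadic values of $s$, we get
\begin{equation}\label{eq:sums}
\int_{\BB_2}|h|\,\ell^{1-m}\,d\mm\le C\eps,\qquad
\int_{\BB_2}|h|^2\ell^{-m}\,d\mm\le C\eps,\qquad
\int_{\BB_2}\ell^{2-m}\,d\mm\le C .
\end{equation}
For the middle sum we used that there are $O(\log(1/\eps))$ scales.

\textbf{Step 2.} Let $\chi$ be a cut-off function equal to $1$ on $\BB_{3/2}$ and supported in $\BB_{7/4}$. Let $\tilde\chi$ be one equal to $1$ on $\BB_{7/4}$ and supported in $\BB_2$. Put
\[
X=\chi\,\ell^{2-m}y,\qquad Y=\chi\,\ell^{2-m}\,e\otimes e-C_1\tilde\chi\,\ell^{3-m}I .
\]
The terms of $\EE(X)$ containing $D\chi$ are $O(\ell^{3-m})$. So \eqref{eq:field} gives $\EE(X)\ge Y$ for a suitable $C_1=C_1(n)$. Again
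\[
|DX|+|Y|\le C\ell^{2-m},\qquad |D^3X|+|D^2Y|\le C\ell^{-m}.
\]
By \eqref{eq:green},
\[
-\Delta_0Y=m(m-2)\,\chi\,r^2\ell^{-m-2}\,e\otimes e+O(\ell^{1-m}).
\]
Lemma \ref{lem:key} and \eqref{eq:sums} now give
\[
\int\chi\,r^2\ell^{-m-2}\,h(e,e)\,d\mm\le C\eps .
\]
The integrand is non-negative, and $\chi r^2\ell^{-m-2}\ge cr^{-m}$ on $T$. This proves the claim.
\end{proof}

\subsection{Control of the length of the fibres}

\begin{proof}[Proof of Theorem \ref{thm:chart}]
Let $x\ne x'$ be points of $B_1(p)$. Their images $a=u(x)$ and $b=u(x')$ lie in $\BB_1$, and $|b-a|\le d(x,x')$. Let $L$ be the line through $a$ and $b$, with direction $e=(b-a)/|b-a|$. Let $r$ and $T$ be as in Proposition \ref{prop:tube}. For $y\perp e$ with $|y|<r$, let $\sigma_y$ be the segment from $a+y$ to $b+y$. These segments fill a cylinder $T'\subset T$.

Let $A'$ be the restriction of the quadratic form $A$ to $e^\perp$. Cramer's rule gives $g(e,e)=\det A'/\det A$. By Fubini's theorem, \eqref{eq:det} and Proposition \ref{prop:tube},
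\begin{align*}
\int_{|y|<r}\big(\operatorname{Length}_g(\sigma_y)-|b-a|\big)\,dy
&=\int_{T'}\big(\sqrt{\det A'}-\sqrt{\det A}\big)\,d\mm\\
&\le\int_T\big(\tfrac12h(e,e)+C|h|^2\big)\,d\mm\le C\eps\,r^{n-1}.
\end{align*}
Hence some $\sigma_y$ has length at most $|b-a|+C\eps$. By \eqref{eq:holder}, its endpoints are within distance $Cr^{1-\eta}\le C\eps$ of $x$ and $x'$. So $d(x,x')\le|b-a|+C\eps$. Undoing the normalization of $u$ gives \eqref{eq:chart}.

We return to the original manifold and map. Lemma \ref{lem:start} shows that $u$ is a diffeomorphism of $B_1(p)$ onto an open set. By \eqref{eq:chart}, $|u|\ge1-C\eps$ on $\partial B_1(p)$. The image is therefore open and closed in $\BB_{1-C\eps}$, and so contains this ball.
\end{proof}

\section{Quantitative Colding's Theorem on the sphere}

Throughout this section $M^n$ is closed and connected with $\Ric\ge(n-1)g$. We choose eigenfunctions with $\Delta f_i=-\lambda_if_i$ and $\fint f_if_j=\delta_{ij}/(n+1)$.

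\subsection{Control of the eigenfunctions}

\begin{lemma}\label{lem:gram}
Let $k\in\{n,n+1\}$ and $\eps=\lambda_k-n\le1$. Define $G_{ij}=f_if_j+\langle\nabla f_i,\nabla f_j\rangle$ for $1\le i,j\le k$. Then
\[
|f_i|+|\nabla f_i|\le C,\qquad G\le(1+C\eps)I,\qquad \fint|G-I|\le C\eps,\qquad \fint|\nabla^2f_i+f_ig|^2\le C\eps .
\]
\end{lemma}

\begin{proof}
Bochner's formula gives $\Delta G_{ii}\ge-2\lambda_iG_{ii}$, so the first bound follows from \eqref{MV}. Let $f=\sum\xi_if_i$ with $|\xi|=1$, and let $v=G(\xi,\xi)=f^2+|\nabla f|^2$. Then $\Delta f+nf$ is $O(\eps)$ in $C^1$. Hence
\[
\tfrac12\Delta v\ge|\nabla f|^2+f\Delta f+\tfrac1n(\Delta f)^2+(n-1)|\nabla f|^2+\langle\nabla f,\nabla\Delta f\rangle\ge-C\eps .
\]
Apply \eqref{WH} to $\max v-v$, on a ball equal to $M$. This gives $\max v\le\fint v+C\eps\le1+C\eps$, which is the second bound. The non-negative matrix $(1+C\eps)I-G$ has mean $O(\eps)$, which gives the third. Finally, the integrated Bochner formula gives
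\[
\fint|\nabla^2f_i+f_ig|^2\le(\lambda_i-1)(\lambda_i-n)\fint f_i^2\le C\eps .\qedhere
\]
\end{proof}

The test function in the next proof is taken from Aubry \cite{Au}.

\begin{proposition}\label{prop:aubry}
We have $\delta_{n+1}\le C\delta_n$.
\end{proposition}

\begin{proof}
We may assume that $\eps=\lambda_n-n$ is small. Then $M$ is orientable by Theorem \ref{thm:classical}. Let $\Omega$ be the volume form, and define a function $\psi$ and a vector field $W$ by
\[
\psi\,\Omega=df_1\wedge\dots\wedge df_n,\qquad
\iota_W\Omega=\sum_{i=1}^n(-1)^if_i\,df_1\wedge\dots\wedge\widehat{df_i}\wedge\dots\wedge df_n .
\]
The Riemannian divergence of $W$ is $-n\psi$. By Stokes' theorem, $\psi$ is orthogonal to $1,f_1,\dots,f_n$. Differentiating the definition of $\psi$ gives $|\nabla\psi-W|\le C\sum_i|\nabla^2f_i+f_ig|$.

Write $f=(f_1,\dots,f_n)$. The Cauchy--Binet formula gives $\psi^2+|W|^2=\det G$. Also
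\[
\psi^2=\det(G-f\otimes f)=1-|f|^2+O(|G-I|).
\]
By Lemma \ref{lem:gram}, $\fint\psi^2=\frac1{n+1}+O(\eps)$ and $\fint|W|^2=\frac n{n+1}+O(\eps)$. Integrating by parts,
\[
\fint|\nabla\psi|^2=\fint|\nabla\psi-W|^2+2n\fint\psi^2-\fint|W|^2=\frac n{n+1}+O(\eps).
\]
Thus $\lambda_{n+1}\le n+C\eps$.
\end{proof}

\subsection{Control of the distances}

\begin{proposition}\label{prop:map}
If $\eps=\lambda_{n+1}-n$ is sufficiently small, there is a $(1+C\eps)$-Lipschitz diffeomorphism $\Phi:M\to\Sn$ with
\[
|d_{\Sn}(\Phi(x),\Phi(x'))-d(x,x')|\le C\eps\qquad\text{for all }x,x'\in M .
\]
\end{proposition}

\begin{proof}
If $\eps=0$, then $M=\Sn$ by Obata's theorem. So assume $\eps>0$, and let $F=(f_1,\dots,f_{n+1})$.

\textbf{Step 1.} We apply Theorem \ref{thm:chart} on the cone over $M$. Fix a smooth positive function $\phi$ on $\R$ with $|\phi'|\le1$, constant for $t\le0$ and equal to $t$ for $t\ge1/2$. The manifold $\hat M=(\R\times M,\,dt^2+\phi^2g)$ is complete, and its Ricci curvature is at least $-C$. On $\{t>1/2\}$ it is the cone over $M$, and its Ricci curvature is non-negative.

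Define $\alpha_i\in[1,1+\eps]$ by $\alpha_i(\alpha_i+n-1)=\lambda_i$. The functions $U_i(t,x)=t^{\alpha_i}f_i(x)$ are harmonic on $\{t>1/2\}$. On $\{1/2<t<2\}$ their Gram matrix is
\[
t^{\alpha_i+\alpha_j-2}\big(\alpha_i\alpha_jf_if_j+\langle\nabla f_i,\nabla f_j\rangle\big)=G_{ij}+O(\eps).
\]
Fix $\rho=\rho(n)<1/400$ so small that $\hat M$, rescaled by the factor $1/\rho$, has Ricci curvature at least $-\eps_0(n+1)$. For $x\in M$, the ball $B_{100\rho}((1,x))$ lies in $\{3/4<t<5/4\}$. Its volume is at least $c\,\vol(M)$ by the Bishop--Gromov inequality. By Lemma \ref{lem:gram}, the Gram matrix of $U$ differs from $I$ by $O(\eps)$ in mean on this ball.

So Theorem \ref{thm:chart} applies after rescaling. It shows that $U$ is a diffeomorphism of $B_\rho((1,x))$ onto its image, and distorts distances there by at most $C\eps$. Comparing $(1,x)$ with $(1+\rho/2,x)$, and then with $(1,x')$, we get
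\begin{equation}\label{eq:F}
|F(x)|=1+O(\eps),\qquad |F(x)-F(x')|=2\sin\frac{d(x,x')}2+O(\eps)\quad\text{if }d(x,x')\le\frac\rho2 .
\end{equation}

\textbf{Step 2.} We construct $\Phi$. For $w\in\R^{n+1}\setminus\{0\}$, let $\Theta(w)$ be the unique point of $\Sn$ on the curve $t\mapsto(t^{\alpha_i}w_i)_i$, $t>0$. The map $\Theta$ is a submersion and depends smoothly on the exponents $\alpha_i$. On $\{1/2\le|w|\le2\}$ it is therefore $C\eps$-close in $C^1$ to $w/|w|$.

Set $\Phi=\Theta\circ F$. The map $\Theta\circ U$ is a submersion near $\{t=1\}$, and $\Theta(U(t,x))=\Phi(x)$. So $\Phi$ is a local diffeomorphism. As $M$ is closed and connected and $\Sn$ is simply connected, $\Phi$ is a diffeomorphism.

The bound $G\le(1+C\eps)I$ shows that $F$ is $(1+C\eps)$-Lipschitz. By \eqref{eq:F} the same holds for $\Phi$, and
\begin{equation}\label{eq:near}
d(x,x')\le d_{\Sn}(\Phi(x),\Phi(x'))+C\eps\qquad\text{if }d(x,x')\le\rho/2 .
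\end{equation}

\textbf{Step 3.} Let $x,x'$ be arbitrary, and consider the preimage under $\Phi$ of a minimizing arc from $\Phi(x)$ to $\Phi(x')$. Starting from $x$, mark on it successively the first point at distance $\rho/2$ from the previous one. When there is no such point, mark $x'$ and stop.

By \eqref{eq:near}, every step but the last covers an arc of length at least $\rho/4$ in $\Sn$. So there are at most $1+4\pi/\rho$ steps. Summing \eqref{eq:near} over them gives $d(x,x')\le d_{\Sn}(\Phi(x),\Phi(x'))+C\eps$. The opposite inequality follows from the Lipschitz bound.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\delta_{n+1}$ is small, Proposition \ref{prop:map} gives $\delta_{\GH}\le C\delta_{n+1}$. Since $\Phi$ is surjective and $(1+C\delta_{n+1})$-Lipschitz, it also gives $\delta_{\vol}\le C\delta_{n+1}$. If $\delta_{n+1}$ is not small, both bounds are trivial. The definition of the radius gives $\delta_{\rad}\le2\delta_{\GH}$. Together with Propositions \ref{prop:spec} and \ref{prop:aubry}, we have shown
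\[
\delta_{\GH}\le C\delta_{n+1}\le C\delta_{\rad}\le C\delta_{\GH},\qquad
\delta_{\vol}\le C\delta_{n+1}\le C\delta_{\vol},\qquad
\delta_n\le\delta_{n+1}\le C\delta_n .
\]
The statement about $\Phi$ is Proposition \ref{prop:map}.
\end{proof}

\section{Quantitative Colding's Theorem on balls}

Here we construct a harmonic chart with error $O(\sqrt\delta)$. The Hessian estimate in Step 2 is a version of the sharp cone estimate of \cite{CJN}, with volume in place of entropy.

\begin{proof}[Proof of Theorem \ref{thm:local}]
We may assume that $\delta>0$ is small. By Theorem \ref{thm:volconv}, $B_{500}(p)$ is close to $\BB_{500}$. Put $x_0=p$, and choose $x_1,\dots,x_n\in B_1(p)$ corresponding to the points $e_i/2$. Let $q_i=d_{x_i}^2/2$ and $B=B_{800}(p)$.

\textbf{Step 1.} Fix $i$ and write $q=q_i$. By Laplacian comparison, $\mu=(n+C\delta)\vol-\Delta q$ is a non-negative measure on $B_R(x_i)$. Since $|\nabla q|^2=2q$,
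\[
\int_{B_R(x_i)}\Big(\frac{R^2}2-q\Big)\,d\mu=\int_{B_R(x_i)}\Big(\frac{nR^2}2-(n+2)q\Big)\,d\vol+O(\delta).
\]
The integral on the right vanishes in $\R^n$. Along the rays from $x_i$, the density of the volume is at most $(1+C\delta)t^{n-1}$, and the total mass is at least $(1-\delta)\omega_nR^n$. So the distribution of $d_{x_i}$ differs from the Euclidean one by $O(\delta)$ in total variation. The right-hand side is therefore $O(\delta)$, and $\mu(B)\le C\delta$.

\textbf{Step 2.} Let $w=w_i$ solve $\Delta w=n$ in $B$, with $v=q-w\in W^{1,2}_0(B)$. Then $\Delta v$ is a measure of total variation at most $C\delta$.

The annulus $B_{900}(p)\setminus B$ has volume at least $c$. So the Sobolev inequality $\|\varphi\|_{2\kappa}\le C\|\nabla\varphi\|_2$ holds on $W^{1,2}_0(B)$, for some $\kappa=\kappa(n)>1$. We use the truncation argument of \cite{BG}. Testing the equation with $v$ truncated at the levels $\pm k$ gives $\int_{\{|v|<k\}}|\nabla v|^2\le Ck\delta$. Hence
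\[
\vol\{|v|\ge k\}\le C(\delta/k)^\kappa,\qquad
\vol\{|\nabla v|>t\}\le Ck\delta/t^2+C(\delta/k)^\kappa .
\]
With $k=\delta(t/\delta)^{2/(1+\kappa)}$, the last bound becomes $C(\delta/t)^{2\kappa/(1+\kappa)}$. Both exponents exceed $1$, so
\begin{equation}\label{eq:W11}
\int_B(|v|+|\nabla v|)\le C\delta .
\end{equation}

The energy estimate gives $\int_B|\nabla w|^2\le C$. Bochner's formula and \eqref{MV} then give $|\nabla w|\le C$ on $B_{400}(p)$. On this ball,
\[
\big|\tfrac12|\nabla w|^2-w\big|\le C(|v|+|\nabla v|),\qquad
\Delta\big(\tfrac12|\nabla w|^2-w\big)\ge|\nabla^2w-g|^2-C\delta .
\]
Integrating against a cut-off function and using \eqref{eq:W11}, we get $\int_{B_{200}(p)}|\nabla^2w-g|^2\le C\delta$.

\textbf{Step 3.} The functions $u_i=2(w_0-w_i)$, $1\le i\le n$, are harmonic. They satisfy $|\nabla u|\le C$ on $B_{200}(p)$ and $\int_{B_{200}(p)}|\nabla^2u|^2\le C\delta$. Let $\bar A$ be the mean of their Gram matrix on $B_{100}(p)$. The Poincar\'e inequality gives
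\[
\fint_{B_{100}(p)}|A-\bar A|\le C\sqrt\delta .
\]
By \eqref{eq:W11}, $u_i$ is close in $L^1$ to $2(q_0-q_i)$, which tends to the Euclidean function $z_i-1/4$ as $\delta\to0$. So the variance of $\xi\cdot u$ on $B_{100}(p)$ is at least $c|\xi|^2$. The Poincar\'e inequality then gives $\bar A\ge cI$.

Theorem \ref{thm:chart} now applies to $\bar A^{-1/2}(u-u(p))$, with $\eps=C\sqrt\delta$. It yields $d_{\GH}(B_1(p),\BB_1)\le C\sqrt\delta$.

\textbf{Step 4.} We prove optimality. For $n\ge4$, let $(M,g_0)$ be the product of the Eguchi--Hanson manifold with $\R^{n-4}$. It is complete, Ricci-flat and not flat. So some plane at some point $p$ has sectional curvature $K_0>0$. Let $g=t^{-2}g_0$ with $t$ small.

On a Ricci-flat manifold the volume density in normal coordinates is $1+O(|z|^4)$. Hence $g$ satisfies the assumptions with $\delta=O(t^4)$.

Let $e_1,e_2$ be a $g$-orthonormal basis of the chosen plane, and consider the quadrilateral with vertices $\exp_p(\pm e_1/2)$ and $\exp_p(\pm e_2/2)$. The squares of its diagonals add up to $2$. The squares of its sides add up to $2-K_0t^2/12+O(t^3)$. For any four points of $\R^n$, the first sum is at most the second. Therefore $d_{\GH}(B_1(p),\BB_1)\ge c_0t^2$, with $c_0>0$ independent of $t$.
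\end{proof}

\end{document}
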